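\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Neg}{{\rm Neg}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\sm}{\smallsetminus}

\begin{document}
\title[Antiprisms and branched coverings]
{Antiprisms and branched coverings of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Alexander, every closed oriented piecewise linear
manifold of dimension $n$ is a branched covering of the $n$-sphere.
The number of sheets in his construction grows with the size of a
triangulation. Bounds which depend only on $n$ are known for $n \le 4$.

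This paper proves that such a bound exists for smooth manifolds of
every dimension, and hence for all piecewise linear manifolds of
dimension at most seven. The covering is obtained from a folded map to
$\RR^n$ by two operations which resemble the antiprism construction. The first turns
many orientation reversing cells into one new sheet, at the price of
adding $1$-handles to the manifold. The second removes all these
handles with a single further sheet.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Branched coverings of the sphere provide one of the oldest ways to
present a manifold. Alexander \cite{Al20} showed in 1920 that every
closed oriented piecewise linear (PL) manifold of dimension $n$ admits
a branched covering onto $S^n$. His covering is read off from a
triangulation, and its degree grows with the number of facets. In low
dimensions much better is possible. Every closed connected oriented
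surface is a double branched covering of $S^2$. Three sheets suffice
in dimension three, by the theorem of Hilden, Hirsch and Montesinos
\cite{Hil76, Hir74, Mo76}, and four sheets suffice for PL
$4$-manifolds, by a theorem of Piergallini \cite{Pi95}; see also
\cite{PZ19}. In the other direction, Berstein and Edmonds \cite{BE78}
proved that the $n$-dimensional torus needs at least $n$ sheets.

These results suggest the well known conjecture that $n$ sheets are
always enough. The proofs in dimensions three and four depend on
presentations of manifolds which are special to these dimensions. To
the best of our knowledge, even the following weaker question has been
open for every $n \ge 5$.

\begin{question} \label{que:main}
Is there a number $d(n)$ such that every closed connected oriented
$n$-manifold is a branched covering of $S^n$ with at most $d(n)$ sheets?
\end{question}

Our main result gives an affirmative answer for smooth manifolds, which
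are considered here with their natural PL structure.

\begin{theorem} \label{thm:mainA}
For every $n \ge 3$ there exists a number $d(n) = n^{O(n)}$ such that
every closed connected oriented smooth $n$-manifold admits a PL branched
covering onto $S^n$ of degree $d$, for every $d \ge d(n)$. The same
holds for all closed connected oriented PL manifolds of dimension
$3 \le n \le 7$.
\end{theorem}

We deduce this from a combinatorial statement, in which the total size
of the triangulation in Alexander's bound is replaced by its local size.

\begin{theorem} \label{thm:mainB}
Let $M$ be a closed connected oriented PL manifold of dimension
$n \ge 3$ which has a triangulation with at most $L$ facets at every
vertex. Then $M$ admits a PL branched covering onto $S^n$ of degree $d$,
for every $d \ge n^6 L^2$.
\end{theorem}

We do not obtain the conjectured value $d(n) = n$. For nonsmoothable PL
manifolds, which exist only for $n \ge 8$, we only obtain the bound of
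Theorem~\ref{thm:mainB}.

The proof uses two operations which resemble the antiprism construction. Antiprism
triangulations were introduced by Izmestiev and Joswig \cite{IJ03} in
their work on branched coverings of $S^3$. We refer to the treatment of
Athanasiadis, Brunink and Juhnke-Kubitzke \cite{ABJ22}, who isolate the
step which is applied to a single face and show that the resulting ball
is complementary to that face in a sphere. Our first operation
replaces a cell on which a map reverses orientation by the
complement of its image. Applied simultaneously to many cells with
disjoint images, this costs only one sheet, but it adds summands
$S^1 \times S^{n-1}$ to the manifold. The second creates a reversed copy
of a thin region, which can then be replaced by its complement in the
same way. This removes the unwanted summands, however many there are.

\begin{theorem} \label{thm:mainC}
Let $M$ be a closed connected oriented PL manifold of dimension
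$n \ge 3$ and let $r \ge 0$. If $M \,\#\, r(S^1 \times S^{n-1})$ admits
a branched covering onto $S^n$ of degree $d$, then $M$ admits one of
degree $d+1$.
\end{theorem}

Several ingredients have earlier sources. Sending a single cell to the
complement of its image is the idea of Alexander's proof. The case
$r=0$ of Theorem~\ref{thm:mainC} is the classical stabilization of a
branched covering, and the general case is in the spirit of the cut and
paste constructions of \cite{BE79, Mo76}. The proof also needs a map
$M \to \RR^n$ in which few cells overlap. Smooth maps to $\RR^n$ whose
fibers have size bounded in terms of $n$ go back to Gromov \cite{Gr10},
and we claim no novelty for the plan of first mapping to $\RR^{n-1}$ and
then separating the resulting curves. Since we must control closed
cells, and not only points, we give a direct PL construction.

The paper is organized in the following way. Section~\ref{sec:pre}
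collects the required background. Section~\ref{sec:anti} recalls the
antiprism construction and defines two operations on maps.
Theorem~\ref{thm:mainC} is proved in Section~\ref{sec:handles}, and maps
with small overlap are constructed in Section~\ref{sec:overlap}.
Section~\ref{sec:proof} combines these results to prove
Theorems~\ref{thm:mainA} and~\ref{thm:mainB}. Some questions which
remain open are listed in Section~\ref{sec:direct}.

\section{Preliminaries}
\label{sec:pre}

This section fixes terminology and states the known results which are
used later. Unless stated otherwise, manifolds, maps and isotopies are
PL and $n \ge 3$. We write $V^\circ$ for the interior of a manifold $V$.
Compact subsets of $\RR^n$ are viewed as subsets of $S^n$ by placing
them inside a large simplex.

\subsection{Triangulations}
\label{sec:triang}

Let $K$ be a triangulation of a closed $n$-manifold $M$. Its faces of
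dimensions $n$ and $n-1$ are called \emph{facets} and \emph{ridges},
respectively. Every ridge lies in exactly two facets. We call $K$
\emph{$L$-bounded} if every vertex lies in at most $L$ facets.

A map from $M$ to a Euclidean space is \emph{$K$-affine} if it is affine
on every facet. Such a map can be prescribed freely on the vertices.
Given a facet $\sigma$, we denote by $d_\sigma$ the $K$-affine function
which equals $0$ at the vertices of $\sigma$ and $1$ at all other
vertices. This function is nonnegative and its zero set is $\sigma$.

The following statement comes from Whitney's proof of the triangulation
theorem \cite[Chapter~IV, Part~B]{Wh57}; see \cite{BKW21} for a modern
account of the method.

\begin{proposition} \label{prop:whitney}
{\rm (\cite{Wh57})} Every closed smooth $n$-manifold has a smooth
triangulation which is isomorphic to a subcomplex of the second
barycentric subdivision of the tiling of $\RR^{2n+1}$ by unit cubes.
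\end{proposition}

Set $m = 2n+1$. A vertex of this subdivision lies in at most $2^m$
cubes, each cube is cut into $2^m m! \, (m+1)!$ simplices of dimension
$m$, and each of these has at most $2^{m+1}$ faces. Hence, Whitney's
triangulation is $L(n)$-bounded, where
\begin{equation} \label{eq:Ln}
L(n) \ = \ 2^{6n+4} \, (2n+1)! \, (2n+2)!.
\end{equation}
We also recall that every PL manifold of dimension at most seven admits
a compatible smooth structure; see \cite{HM74}.

\subsection{PL manifolds}
\label{sec:pl}

We will use general position and the following standard facts
\cite[Chapters~3--5]{RS72}, in which $M$ is a closed oriented
$n$-manifold.
\begin{itemize}
\item[(i)]
If $V \subset M$ is a compact $n$-dimensional submanifold, then
$M \sm V^\circ$ is a manifold with boundary $\partial V$.
\item[(ii)]
Suppose that $M$ is connected. Then $M \,\#\, S^n \cong M$. Removing the
interiors of two disjoint $n$-balls from $M$ and identifying the two
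boundary spheres, compatibly with the orientation, produces
$M \,\#\, (S^1 \times S^{n-1})$.
\item[(iii)]
A compact $n$-dimensional submanifold of $M$ which is a neighborhood of
a polyhedron $\Theta$ and collapses to $\Theta$ is a regular
neighborhood of $\Theta$. Any two regular neighborhoods of $\Theta$ are
ambient isotopic.
\end{itemize}

\subsection{Branched coverings}
\label{sec:cover}

A map $g: M \to N$ between closed oriented $n$-manifolds, with $N$
connected, is \emph{nondegenerate} if its fibers are finite. Such a map
is simplicial for suitable triangulations and is injective on each
facet, where it either preserves or reverses orientation. The union of
the facets on which it reverses orientation is the \emph{negative part}
$\Neg(g)$. It does not depend on the triangulations. The degree of $g$
is the number of preimages of a generic point, counted with signs.

We call a nondegenerate map $g$ a \emph{branched covering} if
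$\Neg(g) = \varnothing$. This is the usual notion. Indeed, two facets
with a common ridge are then mapped to different sides of the image of
that ridge. Thus, $g$ is a local homeomorphism outside the
$(n-2)$-skeleton of $M$, and it is an ordinary covering with $\deg(g)$
sheets over the complement of the $(n-2)$-skeleton of $N$.

\section{The antiprism construction}
\label{sec:anti}

This section recalls the antiprism construction and defines two operations on
nondegenerate maps. One removes negative regions and the other creates
them.

Let $\sigma$ be a simplex with vertices $v_0, v_1,\dots,v_k$ and let
$u_0, u_1,\dots,u_k$ be new vertices. The \emph{antiprism} over
$\partial \sigma$ \cite[Section~3]{ABJ22} is the simplicial complex with
facets
\[ \{u_i : i \in I\} \cup \{v_j : j \notin I\}, \qquad
   \varnothing \ne I \subseteq \{0, 1,\dots,k\}. \]
It triangulates $\sigma$ without subdividing $\partial \sigma$.
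Replacing the star of a face $\sigma$ by the join of its link with this
antiprism is called a \emph{crossing operation}
\cite[Section~4]{ABJ22}. Two properties matter to us.
\begin{itemize}
\item[(A)]
Together with $\sigma$, the antiprism forms the boundary of a
cross-polytope. Thus, it is the complement of $\sigma^\circ$ in a
$k$-sphere (cf. \cite[Remark~3.1]{ABJ22}).
\item[(B)]
The assignment $u_i \mapsto v_i$ folds the antiprism onto $\sigma$ and
fixes $\partial \sigma$. For $k=1$ the antiprism is the path
$v_0, u_1, u_0, v_1$, and the folding reverses the middle edge only.
\end{itemize}

Property (A) has an analogue in the following definition. Let $g: M \to S^n$ be
nondegenerate and let $V \subset M$ be a nonempty compact
$n$-dimensional submanifold on which $g$ is an orientation reversing
embedding. We set
\[ M^V \ = \ (M \sm V^\circ) \, \cup \, (S^n \sm g(V)^\circ), \]
where the two pieces are glued by $g: \partial V \to \partial g(V)$. We
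define $g^V: M^V \to S^n$ to be $g$ on the first piece and the inclusion
on the second. We say that $g^V$ is obtained from $g$ by \emph{crossing
along} $V$.

\begin{proposition} \label{prop:cross}
\begin{itemize}
\item[(a)]
The orientations of the two pieces make $M^V$ a closed oriented
manifold. The map $g^V$ is nondegenerate, its negative part is the
closure of $\Neg(g) \sm V$, and $\deg(g^V) = \deg(g) + 1$.
\item[(b)]
If $M$ is connected and $V$ is a disjoint union of $m$ balls, then
\[ M^V \ \cong \ M \,\#\, (m-1)(S^1 \times S^{n-1}). \]
\end{itemize}
\end{proposition}

\begin{proof}
Both pieces are manifolds by (i). The map
$g: \partial V \to \partial g(V)$ reverses the boundary orientations.
Passing to complements changes both of these orientations, so the gluing
map reverses the boundary orientations of the two pieces. Hence, their
orientations fit together. The inclusion of the second piece preserves
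orientation, which gives the statement on the negative part. A generic
point of $g(V)$ loses one negative preimage and a generic point outside
$g(V)$ gains one positive preimage. This proves (a).

For (b), we remove the $m$ pairs of corresponding balls from the
disjoint union of $M$ and $S^n$, and glue the resulting spheres, one
pair at a time. The first pair produces $M \,\#\, S^n \cong M$. By (ii),
each further pair adds a summand $S^1 \times S^{n-1}$.
\end{proof}

\begin{example} \label{ex:alexander} \rm
Let $K$ be the barycentric subdivision of a triangulation of $M$.
Coloring its vertices by dimension maps $K$ onto one facet of the
boundary of the $(n+1)$-dimensional cross-polytope. This map has degree
zero and reverses orientation on half of the facets. By (A), crossing
along one of these facets amounts to replacing it with its antiprism and
sending each new vertex $u_i$ to the antipode of the image of $v_i$.
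Crossing along all of them, one after another, proves Alexander's
theorem with one sheet for every two facets of $K$.
\qed
\end{example}

The second operation folds a whole family of segments, as in (B).

\begin{proposition} \label{prop:fold}
Let $F$ be a compact connected $(n-1)$-manifold with nonempty boundary
which collapses to a polyhedron $\Theta \subset F^\circ$. Suppose that
$H = F \times [-1,1]$ is embedded in a closed connected oriented
$n$-manifold $M$. Then there is a nondegenerate map $p: M \to M$ of
degree one whose negative part $V$ is a regular neighborhood of
$\Theta \times \{0\}$ and is embedded by $p$ into $H$.
\end{proposition}

\begin{proof}
Choose a collar $\partial F \times [0,1]$ of $\partial F$ in $F$. Let
$\delta: F \to [0,1/4]$ be one quarter of the collar coordinate on the
collar and let it be $1/4$ elsewhere. Thus, $\delta$ vanishes exactly on
$\partial F$. Over each $x \in F$ we cut the segment
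$|s| \le 3\delta(x)$ into thirds and fold it as in (B). Explicitly, we
set $p(x,s) = (x, p_x(s))$, where
\[ p_x(s) \ = \ \begin{cases}
   -3s, & \text{if $|s| \le \delta(x)$,} \\
   3s - 6\,\sgn(s)\,\delta(x), &
        \text{if $\delta(x) \le |s| \le 3\delta(x)$,} \\
   s, & \text{if $|s| \ge 3\delta(x)$.}
   \end{cases} \]
This is a PL map $H \to H$ which fixes $\partial H$. We extend it to $M$
by the identity and get a map of degree one.

The function $p_x$ is strictly decreasing in the first case and strictly
increasing on each of the other intervals. Therefore, $p$ is
nondegenerate, its negative part is
\[ V \ = \ \{ (x,s) \in H : |s| \le \delta(x) \}, \]
and $p$ is injective on $V$. Near $\partial F \times \{0\}$ the set $V$
is the product of $\partial F$ with a planar sector, so $V$ is a
manifold. It is a neighborhood of $\Theta \times \{0\}$ and it collapses
to $F \times \{0\}$, hence to $\Theta \times \{0\}$. The proof follows
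from (iii).
\end{proof}

\section{Removing handles}
\label{sec:handles}

This section proves Theorem~\ref{thm:mainC}. All the unwanted summands
are carried by one graph. Since $n \ge 3$, a branched covering can be
made injective near that graph, and the two operations of
Section~\ref{sec:anti} can be applied there.

\medskip
\noindent
\emph{Proof of Theorem~\ref{thm:mainC}}.
Let $M' = M \,\#\, r(S^1 \times S^{n-1})$ and let $h: M' \to S^n$ be a
branched covering of degree $d$. Given a connected $n$-dimensional
submanifold $V \subset M'$, we write $\overline{V}$ for $V$ with the
opposite orientation. We say that $V$ is \emph{split} if there is an
orientation preserving homeomorphism
\[ M' \sm V^\circ \ \cong \ M \,\#\, \overline{V} \]
which is the identity on $\partial V$. Here the connected sum is formed
in the interior of $\overline{V}$. Ambient isotopies of $M'$ carry split
submanifolds to split submanifolds.

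Let $F$ be the boundary connected sum of $r$ copies of
$S^1 \times D^{n-2}$, or an $(n-1)$-ball if $r=0$. Then $F$ collapses to
a wedge $\Theta \subset F^\circ$ of $r$ circles. The double
$H \cup \overline{H}$ of $H = F \times [-1,1]$ is the connected sum of
$r$ copies of $S^1 \times S^{n-1}$. Forming the connected sum with $M$
inside $\overline{H}$, we realize $H$ as a split submanifold of $M'$. It
is a regular neighborhood of $\Theta = \Theta \times \{0\}$.

We first arrange that $h$ is injective on $H$. Fix triangulations for
which $h$ is simplicial. Since $1 + (n-2) < n$, an ambient isotopy moves
$\Theta$ off the $(n-2)$-skeleton of $M'$. Then $h$ is a local
homeomorphism near $\Theta$, so small pieces of $h(\Theta)$ can be moved
independently by moving the corresponding pieces of $\Theta$. Since
$1+1 < n$, general position gives a further small ambient isotopy after
which $h$ is injective on $\Theta$. A local homeomorphism which is
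injective on a compact set is injective on a neighborhood of that set.
By (iii), one more ambient isotopy shrinks $H$ into this neighborhood.

Now let $p: M' \to M'$ and $V$ be given by
Proposition~\ref{prop:fold} and set $g = h \circ p$. This is a
nondegenerate map of degree $d$. Its negative part is $V$, because $h$
has empty negative part, and it is injective on $V$, because $p$ embeds
$V$ into $H$. By Proposition~\ref{prop:cross} (a), crossing along $V$
gives a branched covering $(M')^V \to S^n$ of degree $d+1$.

It remains to identify $(M')^V$. Both $V$ and $H$ are regular
neighborhoods of $\Theta$, so $V$ is split. Hence,
\[ (M')^V \ \cong \ (M \,\#\, \overline{V}) \, \cup \,
   (S^n \sm g(V)^\circ), \]
where the gluing map is the restriction of $g$ to $\partial V$. This
map extends to the orientation preserving homeomorphism
$g: \overline{V} \to g(V)$. Therefore, the union of $\overline{V}$ and
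$S^n \sm g(V)^\circ$ is a sphere and
$(M')^V \cong M \,\#\, S^n \cong M$.
\qed

\section{Maps with small overlap}
\label{sec:overlap}

Throughout this section, $K$ is an $L$-bounded triangulation of a closed
$n$-manifold $M$ and
\[ b \ = \ (n-1)^2 L. \]
By a \emph{tiling} of $M$ we mean a finite collection of $n$-dimensional
convex polytopes, called \emph{cells}, which are contained in facets of
$K$, cover $M$ and have pairwise disjoint interiors. The aim is to prove
the following statement.

\begin{theorem} \label{thm:overlap}
There exist a map $g: M \to \RR^n$ and a tiling of $M$ such that $g$ is
affine and injective on every cell and every point of $\RR^n$ lies in
the images of at most $nb^2$ cells.
\end{theorem}

The first $n-1$ coordinates of $g$ will be generic. Their fibers may be
long and may have many components, but they branch at few places. This
allows us to separate the points of nearby fibers by a last coordinate.
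The local choices are then glued by taking a maximum, a device familiar
from convex analysis.

\subsection{Fibers of a generic map}
\label{sec:fibers}

\begin{lemma} \label{lem:generic}
There exist $K$-affine maps $f: M \to \RR^{n-1}$ and $w: M \to \RR$ such
that:
\begin{itemize}
\item[(a)]
$f$ is injective on every ridge and $(f,w)$ is injective on every facet,
\item[(b)]
the images under $f$ of $n$ pairwise disjoint $(n-2)$-faces never have a
common point.
\end{itemize}
\end{lemma}

\begin{proof}
We choose the values at the vertices generically. Then (a) is clear. The
images of the faces in (b) span $n$ affine hyperplanes in $\RR^{n-1}$. A
common point would force the $n \times n$ determinant formed by the
coefficients of their equations to vanish. This determinant is a
polynomial in the chosen values. It is not identically zero, since the
faces have no common vertices and so the hyperplanes can be prescribed
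independently.
\end{proof}

We fix such $f$ and $w$. For $y \in f(M)$, let $S_y$ be the set of
facets which meet $f^{-1}(y)$. Two distinct facets in $S_y$ are
\emph{adjacent over $y$} if they have a common point in $f^{-1}(y)$.

\begin{lemma} \label{lem:label}
For every $y \in f(M)$ there is an injective map $c: S_y \to \ZZ$ with
the following property. For every $t \in \RR$, there are at most $b^2$
pairs $(\sigma, \tau) \in S_y \times S_y$ such that $\sigma$ and $\tau$
are equal or adjacent over $y$ and
\[ c(\sigma) \ \le \ t \ \le \ c(\tau). \]
\end{lemma}

\begin{proof}
Call a facet in $S_y$ \emph{singular} if one of its $(n-2)$-faces meets
$f^{-1}(y)$, and \emph{regular} otherwise. Consider a maximal family of
pairwise disjoint $(n-2)$-faces which meet $f^{-1}(y)$. By
Lemma~\ref{lem:generic} (b), it has at most $n-1$ members and hence it
covers at most $(n-1)^2$ vertices. By maximality, every singular facet
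contains one of these vertices. Thus, there are at most $b$ singular
facets.

By Lemma~\ref{lem:generic} (a), the fiber meets each $\sigma \in S_y$ in
the intersection of $\sigma$ with a line which is transverse to all
ridges of $\sigma$. This intersection is a segment or a point, and at
most two of its points lie in relative interiors of ridges. Each such
point belongs to exactly one other facet. A regular facet can meet
another facet in $f^{-1}(y)$ only at a point of this kind. Consequently,
a regular facet is adjacent over $y$ to at most two facets, and a
singular facet is adjacent over $y$ to at most two regular facets.

The adjacency graph on the regular facets is therefore a disjoint union
of paths and cycles. We label its components by disjoint blocks of
consecutive integers, so that adjacent labels differ by at most two. A
path is labeled in order. A cycle is labeled by moving away from a
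starting point alternately in the two directions. The singular facets
receive distinct unused labels.

Now fix $t$. At most one of the pairs to be counted has $\sigma = \tau$.
At most five consist of distinct regular facets, since $t$ lies in at
most two intervals of the form $[a,a+1]$ and in at most three of the form
$[a,a+2]$, with $a \in \ZZ$. There are at most $\binom{b}{2} + 2b$
adjacencies which involve a singular facet, and each contributes at most
one ordered pair. The total is at most $\binom{b}{2} + 2b + 6$. This
does not exceed $b^2$, since $n \ge 3$ and $L \ge 2$ give $b \ge 8$.
\end{proof}

\subsection{The last coordinate}
\label{sec:height}

We first turn the labels into a function which works for all fibers near
a given one.

\begin{lemma} \label{lem:local}
Every $y_0 \in f(M)$ has an open neighborhood $U \subseteq \RR^{n-1}$
for which there is a finite nonempty family $(\ell_\tau)_{\tau \in S}$
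of $K$-affine functions with the following property. Let
$u = \max_{\tau \in S} \ell_\tau$. Then for every $y \in U$ and
$t \in \RR$ there are at most $b^2$ pairs $(\sigma, \tau)$, with $\sigma$
a facet of $K$ and $\tau \in S$, such that some $x \in \sigma$ satisfies
\begin{equation} \label{eq:local}
f(x) = y \qquad \text{and} \qquad u(x) = \ell_\tau(x) = t.
\end{equation}
\end{lemma}

\begin{proof}
Let $S = S_{y_0}$, let $c$ be given by Lemma~\ref{lem:label} and set
\[ \ell_\tau \ = \ c(\tau) - A \, d_\tau \]
for $\tau \in S$, where $A > 0$. If $\sigma, \tau \in S$ are neither
equal nor adjacent over $y_0$, then $d_\tau$ is positive on the compact
set $\sigma \cap f^{-1}(y_0)$. We choose $A$ so large that
$\ell_\tau < c(\sigma)$ on this set, for all such pairs. By compactness,
$y_0$ has a neighborhood $U$ such that these inequalities remain valid on
$\sigma \cap f^{-1}(U)$ and no facet outside $S$ meets $f^{-1}(U)$.

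Suppose that $y \in U$ and that $x \in \sigma$
satisfies~(\ref{eq:local}). Then $\sigma \in S$ and
\[ c(\sigma) \ = \ \ell_\sigma(x) \ \le \ u(x) \ = \ t \ = \
   \ell_\tau(x) \ \le \ c(\tau). \]
In particular, $\ell_\tau(x) \ge c(\sigma)$, so $\sigma$ and $\tau$ are
equal or adjacent over $y_0$. The proof follows from
Lemma~\ref{lem:label}.
\end{proof}

\noindent
\emph{Proof of Theorem~\ref{thm:overlap}}.
The neighborhoods of Lemma~\ref{lem:local} cover the compact set $f(M)$.
Choose $\varepsilon > 0$ so that every subset of $f(M)$ of diameter at
most $4\varepsilon$ lies in one of them. Choose a finite set
$Z \subset \RR^{n-1}$ such that every point of $f(M)$ is at distance less
than $\varepsilon$ from $Z$. Perturbing $Z$, we may assume that no point
of $\RR^{n-1}$ is equidistant from $n+1$ points of $Z$. For each
$z \in Z$ we select data $U_z$, $(\ell_{z,\tau})_\tau$ and $u_z$ as in
Lemma~\ref{lem:local}, so that $U_z$ contains all points of $f(M)$ within
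distance $2\varepsilon$ of $z$.

For $y \in f(M)$ let $\mu(y) = \min_{z \in Z} |y-z|^2$. For every set
$Z' \subseteq Z$ with $n+1$ elements, the continuous function
$\max_{z \in Z'} |y-z|^2 - \mu(y)$ is positive on $f(M)$. Hence, there
exists $0 < \kappa \le \varepsilon^2$ such that
\[ Z_y \ = \ \{ z \in Z : |y-z|^2 \le \mu(y) + \kappa \} \]
has at most $n$ elements for every $y \in f(M)$. Note that $y \in U_z$
for all $z \in Z_y$, since $\mu(y) + \kappa < 2\varepsilon^2$.

Choose $B > 0$ so that $B\kappa > 2|u_z(x)|$ for all $z \in Z$ and
$x \in M$. The function
\[ q_z(y) \ = \ B \, (|y|^2 - |y-z|^2) \ = \
   B \, (2 \langle y, z \rangle - |z|^2) \]
is affine in $y$. We define
\begin{equation} \label{eq:glue}
u \ = \ \max_{z \in Z} \, (u_z + q_z \circ f) \ = \
  \max_{z, \tau} \, (\ell_{z,\tau} + q_z \circ f).
\end{equation}
By the choice of $B$, the first maximum at a point $x$ can be attained
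only by elements $z \in Z_{f(x)}$.

On each facet $\sigma$, the function $u$ is a maximum of finitely many
affine functions. Its $n$-dimensional domains of linearity are therefore
convex polytopes and, as $\sigma$ varies, they form a tiling of $M$. To
each cell $C$ we assign a triple $(\sigma, z, \tau)$ such that
$C \subseteq \sigma$ and $u = \ell_{z,\tau} + q_z \circ f$ on $C$.
Different cells receive different triples.

Suppose that $(y,t) = (f(x), u(x))$ for some point $x$ of the cell with
triple $(\sigma, z, \tau)$. Then $z$ attains the first maximum
in~(\ref{eq:glue}) at $x$. Thus, $z \in Z_y$, $y \in U_z$ and
\[ u_z(x) \ = \ \ell_{z,\tau}(x) \ = \ t - q_z(y). \]
Given $(y,t)$, there are at most $n$ choices for $z$. For each of them
there are at most $b^2$ choices for $(\sigma, \tau)$, by
Lemma~\ref{lem:local}. This shows that no $nb^2 + 1$ cells have images
under $(f,u)$ with a common point.

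Finally, let $g = (f, u + \eta w)$. This map is affine on every cell.
There are finitely many cells and they are compact, so the conclusion of
the previous paragraph holds for $g$ as well if $|\eta|$ is small. On
each cell, the determinant of $g$ is an affine function of $\eta$ with
nonzero slope, by Lemma~\ref{lem:generic} (a). Hence, $g$ is injective
on every cell for all but finitely many $\eta$ and the proof follows.
\qed

\section{Coverings of bounded degree}
\label{sec:proof}

This section proves the main results. It remains to distribute the
negative cells into few families with disjoint images.

We use the tiling of $\RR^n$ by permutohedra
\cite[Chapter~21]{CS99}. It consists of the Voronoi cells of the image of
$\ZZ^{n+1}$ in $\RR^{n+1} / \RR (1,\dots,1)$. Two distinct tiles meet
exactly when their centers differ by the image of a vector with entries
$0$ and $1$, not all equal. Coloring each tile by the sum of the
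coordinates of its center modulo $n+1$, we get $n+1$ colors such that
distinct tiles of the same color are disjoint.

\medskip
\noindent
\emph{Proof of Theorem~\ref{thm:mainB}}.
Let $g: M \to \RR^n$ and a tiling of $M$ be given by
Theorem~\ref{thm:overlap} and set $D = n(n-1)^4 L^2$. Viewed as a map to
$S^n$, the map $g$ is nondegenerate. It has degree zero, since it is not
surjective.

The images of the cells are compact and no $D+1$ of them have a common
point. Hence, every set of sufficiently small diameter meets the images
of at most $D$ cells. We rescale the permutohedral tiling so that every
tile $Q$ has this property, and we number the cells $C$ for which $g(C)$
meets $Q$ by distinct elements of $\{1, 2,\dots,D\}$, separately for each
$Q$.

The $n$-dimensional sets of the form $C \cap g^{-1}(Q)$ are convex
polytopes. They form a new tiling of $M$, whose cells we call
\emph{pieces}. The \emph{type} of the piece $C \cap g^{-1}(Q)$ is the
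pair consisting of the color of $Q$ and the number of $C$ with respect to
$Q$. There are at most $(n+1)D$ types. Distinct pieces of the same type
are mapped into disjoint tiles. In particular, they are disjoint.

Group the pieces on which $g$ reverses orientation according to their
type, and let $V_1, V_2,\dots,V_k$ be the unions of the nonempty groups.
Then:
\begin{itemize}
\item[$\bullet$]
$k \le (n+1)D$ and $\Neg(g) = V_1 \cup V_2 \cup \cdots \cup V_k$,
\item[$\bullet$]
each $V_i$ is a disjoint union of balls, on which $g$ is an orientation
reversing embedding,
\item[$\bullet$]
$V_j \cap V_i^\circ = \varnothing$ for $i \ne j$.
\end{itemize}
By the last property, crossing along $V_i$ changes neither $V_j$ nor the
map on $V_j$, for $j \ne i$. Thus, we may cross along
$V_1, V_2,\dots,V_k$ in turn. By Proposition~\ref{prop:cross}, the result
is a nondegenerate map
\[ M \,\#\, r(S^1 \times S^{n-1}) \ \longrightarrow \ S^n, \]
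for some $r \ge 0$, which has degree $k$ and empty negative part. It is
therefore a branched covering. Theorem~\ref{thm:mainC} now gives a
branched covering $M \to S^n$ of degree
\[ k+1 \ \le \ (n+1) \, n \, (n-1)^4 L^2 + 1 \ \le \ n^6 L^2. \]
Every larger degree is reached by applying Theorem~\ref{thm:mainC}
repeatedly with $r=0$.
\qed

\medskip
\noindent
\emph{Proof of Theorem~\ref{thm:mainA}}.
By Proposition~\ref{prop:whitney}, Theorem~\ref{thm:mainB} applies to
every closed connected oriented smooth $n$-manifold with $L = L(n)$ as
in~(\ref{eq:Ln}). Thus, we may take $d(n) = n^6 L(n)^2 = n^{O(n)}$. The
second statement follows because PL manifolds of dimension at most seven
are smoothable.
\qed

\section{Further directions}
\label{sec:direct}

We close with three problems which the present method leaves open.

\medskip
\noindent
1. By \cite{BE78} and Theorem~\ref{thm:mainA}, the least number of sheets
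which suffices for all smooth $n$-manifolds lies between $n$ and
$n^{O(n)}$. We have made no attempt to optimize the upper bound. Its
superpolynomial growth comes entirely from $L(n)$, since the bound of
Theorem~\ref{thm:mainB} is polynomial in $n$ and $L$. Is there a bound
which is polynomial in $n$?

\medskip
\noindent
2. The number $L$ enters the proof only through the count of singular
facets in Lemma~\ref{lem:label}. Theorem~\ref{thm:mainA} therefore holds,
with a suitable $d(n)$, for any class of PL $n$-manifolds which have
$L$-bounded triangulations for a common $L$. It would be interesting to
remove the dependence on $L$ from Theorem~\ref{thm:mainB} by a direct
argument, which would answer Question~\ref{que:main} for all PL
manifolds.

\medskip
\noindent
3. The coverings constructed here come with no control on the branch set
or on the local degrees. In dimension three, Izmestiev and Joswig
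\cite{IJ03} obtain every closed oriented manifold by unfolding a suitable
triangulation of the sphere. Can the coverings of
Theorem~\ref{thm:mainA} be chosen to be simple, or to arise from a
similar combinatorial rule, while keeping the degree bounded?

\begin{thebibliography}{99}

\bibitem{Al20}
J.W.~Alexander,
\emph{Note on Riemann spaces},
Bull. Amer. Math. Soc. {\bf 26} (1920), 370--372.

\bibitem{ABJ22}
C.A.~Athanasiadis, J.-M.~Brunink and M.~Juhnke-Kubitzke,
\emph{Combinatorics of antiprism triangulations},
Discrete Comput. Geom. {\bf 68} (2022), 72--106; arXiv:2006.10789.

\bibitem{BE78}
I.~Berstein and A.L.~Edmonds,
\emph{The degree and branch set of a branched covering},
Invent. Math. {\bf 45} (1978), 213--220.

\bibitem{BE79}
I.~Berstein and A.L.~Edmonds,
\emph{On the construction of branched coverings of low-dimensional
manifolds},
Trans. Amer. Math. Soc. {\bf 247} (1979), 87--124.

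\bibitem{BKW21}
J.-D.~Boissonnat, S.~Kachanovich and M.~Wintraecken,
\emph{Triangulating submanifolds: an elementary and quantified version
of Whitney's method},
Discrete Comput. Geom. {\bf 66} (2021), 386--434.

\bibitem{CS99}
J.H.~Conway and N.J.A.~Sloane,
Sphere Packings, Lattices and Groups, third edition,
Springer, 1999.

\bibitem{Gr10}
M.~Gromov,
\emph{Singularities, expanders and topology of maps. Part 2: From
combinatorics to topology via algebraic isoperimetry},
Geom. Funct. Anal. {\bf 20} (2010), 416--526.

\bibitem{Hil76}
H.M.~Hilden,
\emph{Three-fold branched coverings of $S^3$},
Amer. J. Math. {\bf 98} (1976), 989--997.

\bibitem{HM74}
M.W.~Hirsch and B.~Mazur,
Smoothings of Piecewise Linear Manifolds,
Ann. of Math. Studies {\bf 80}, Princeton University Press, 1974.

\bibitem{Hir74}
U.~Hirsch,
\emph{\"Uber offene Abbildungen auf die 3-Sph\"are},
Math. Z. {\bf 140} (1974), 203--230.

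\bibitem{IJ03}
I.~Izmestiev and M.~Joswig,
\emph{Branched coverings, triangulations, and 3-manifolds},
Adv. Geom. {\bf 3} (2003), 191--225.

\bibitem{Mo76}
J.M.~Montesinos,
\emph{Three-manifolds as 3-fold branched covers of $S^3$},
Quart. J. Math. Oxford Ser. (2) {\bf 27} (1976), 85--94.

\bibitem{Pi95}
R.~Piergallini,
\emph{Four-manifolds as 4-fold branched covers of $S^4$},
Topology {\bf 34} (1995), 497--508.

\bibitem{PZ19}
R.~Piergallini and D.~Zuddas,
\emph{On branched covering representation of 4-manifolds},
J. Lond. Math. Soc. (2) {\bf 100} (2019), 1--16.

\bibitem{RS72}
C.P.~Rourke and B.J.~Sanderson,
Introduction to Piecewise-Linear Topology,
Springer, 1972.

\bibitem{Wh57}
H.~Whitney,
Geometric Integration Theory,
Princeton University Press, 1957.

\end{thebibliography}

\end{document}
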